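\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\title{The Singer conjecture fails for linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\G{{\Gamma}}
\def\D{{\mathcal D}}
\def\OO{{\mathcal O}}
\def\bF{{\mathbf F}}
\def\bx{{\mathbf x}}
\def\by{{\mathbf y}}
\def\actdim{\operatorname{actdim}}
\def\obdim{\operatorname{obdim}}
\def\rk{\operatorname{rk}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}

\begin{document}
\maketitle

\begin{abstract}
We construct a closed aspherical 9-manifold with linear fundamental group whose
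fourth and fifth $L^2$-Betti numbers are positive. In particular, over every
field, the homology of a residual tower of finite covers of a closed aspherical
manifold can grow linearly outside the middle dimension.
\end{abstract}

\section{Introduction}

In \cite{bkk} Bestvina, Kapovich and Kleiner turned van Kampen's embedding
obstruction into a lower bound $\obdim\G$ for the {\it action dimension}
$\actdim\G$, the least dimension of a contractible manifold with a properly
discontinuous action of $\G$. Their basic example, a product of $k$ free groups
of rank 2, has action dimension $2k$. It also has nonzero $L^2$-Betti number
$b_k^{(2)}$, and Davis and Okun \cite{do} conjectured that
$b_k^{(2)}(\G)\neq0$ always forces $\actdim\G\geq 2k$. For fundamental groups
of closed aspherical manifolds this amounts to the {\it Singer conjecture}: the
$L^2$-Betti numbers of such a manifold vanish outside the middle dimension. See
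\cite[Chapter 11]{luck:book} for its history and \cite{os} for the relation
between the two conjectures.

We introduce {\it isotropic modules} (Definition \ref{isotropic}). Roughly, such
a module is a system of linear conditions on the 2-cycles of a contractible
2-complex which forces their intersection numbers in a 4-dimensional thickening
to vanish. We show that on a suitable 2-adic building such conditions can leave
room for square summable cycles, and we use these cycles to prove the following.

\begin{thm}\label{1}
There is a closed aspherical PL manifold $M$ of dimension 9 such that
$\pi_1(M)$ embeds in $GL_N(\R)$ for some $N$ and
$$b_4^{(2)}(M)=b_5^{(2)}(M)>0.$$
\end{thm}

\noindent The manifold is obtained by reflections from a counterexample to the
conjecture of Davis and Okun.

\begin{thm}\label{2}
There is a linear group $\G$, with a finite 5-dimensional classifying space and
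$b_5^{(2)}(\G)>0$, which is the fundamental group of a compact aspherical PL
9-manifold with boundary. Thus $\obdim\G\leq\actdim\G\leq 9$.
\end{thm}

Finitely generated linear groups are residually finite, so Theorem \ref{1} has
a consequence for ordinary Betti numbers. A {\it residual tower} is a nested
sequence of finite regular covers whose fundamental groups have trivial
intersection. L\"uck \cite{luck:survey} conjectured that, over any field, the
Betti numbers of a closed aspherical manifold outside the middle dimension grow
sublinearly in every such tower. This is false over every field.

\begin{cor}\label{3}
Let $n\geq 9$ be odd or $n\geq18$ be even. There are a closed aspherical
$n$-manifold with residually finite fundamental group, an integer $k<n/2$ and
a constant $c>0$ such that for every residual tower $(M_i)$ and every field
$\F$
$$\liminf_{i\to\infty}\frac{\dim_\F H_k(M_i;\F)}{\deg M_i}\geq c.$$
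\end{cor}

\begin{proof}
Multiply $M$ or $M\times M$ by closed hyperbolic surfaces to reach dimension
$n$. By the K\"unneth formula $c=b_k^{(2)}>0$ for some $k<n/2$. For $\F=\Q$
the ratios converge to $c$ by L\"uck's approximation theorem
\cite{luck:approx}. Over any other field they are at least as large.
\end{proof}

The closest earlier counterexamples concern variants of the Singer conjecture.
Avramidi \cite{avramidi} disproved it for manifolds whose universal covers are
only rationally acyclic. Avramidi, Okun and Schreve \cite{aos:modp} disproved
L\"uck's conjecture in odd characteristic, using the fact that van Kampen's
obstruction has order 2. Their groups are virtually subgroups of right-angled
Artin groups. For that class Choi \cite{choi} has recently proved the Singer
conjecture, together with a mod 2 version. A proof of the conjecture in
dimension 4 is given in the preprint \cite{openai}.

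Choi's argument shows that a nonzero mod 2 class of low degree cannot be lifted
to a class with coefficients in symmetric tensors. We produce such lifts, for
lattices in $SL_3$, by multiplying polynomials of small degree. Codes on
2-complexes with this multiplication property were introduced by Dinur, Liu and
Zhang \cite{dlz}, and examples of positive rate appear in \cite{ltc}. Frobenius
twists of the local codes, which are essential below, are used on products of
trees in \cite{gj} (see also \cite{bln}). We need more than positive rate,
namely a presentation with fewer equations than unknowns, and we prove
everything we use about codes in Section \ref{section:codes}. The use of graph
products of large finite groups follows \cite{ddjo,aos:hyp}, and the passage to
closed manifolds follows \cite{davis:book,os,aos:edge}.

\section{Isotropic modules}\label{section:isotropic}

Tensor products are over $\Z$ with the diagonal action, $T$ is the interchange
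of two factors, and $V_\pi$ denotes the coinvariants of a $\pi$-module $V$.

Let $Y$ be a finite connected $k$-complex with fundamental group $\pi$ and let
$Y'$ be a subcomplex, possibly empty. Write $\tilde Y'$ for its preimage in the
universal cover $\tilde Y$ and put
$$\D(Y,Y')=H^k_c(\tilde Y,\tilde Y';\Z).$$
This $\pi$-module has one generator for each $k$-cell and one relation for each
$(k-1)$-cell of $Y\setminus Y'$. We regard chains and cochains with
coefficients in $V$ as equivariant $V$-valued functions on the oriented cells
of $\tilde Y$. Then
\begin{equation}\label{top}
\begin{split}
H_k(Y,Y';V)&=\operatorname{Hom}_\pi(\D(Y,Y'),V),\\
H^k(Y,Y';V)&=(V\otimes\D(Y,Y'))_\pi.
\end{split}
\end{equation}
The cycle corresponding to the identity of $\D(Y,Y')$ is the {\it universal
cycle}. The second isomorphism is evaluation on it.

The {\it rank} $\rk V$ of a finitely generated $\pi$-module is the von Neumann
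dimension of $\operatorname{Hom}_\pi(V,\ell^2\pi)$. A module with $b$
generators and $a$ relations has rank at least $b-a$, and
$b_k^{(2)}(Y)=\rk\D(Y)$. We refer to \cite{luck:book} for the standard
properties of dimensions and $L^2$-Betti numbers.

\begin{definition}\label{isotropic}
Let $B$ be a finite aspherical 2-complex with fundamental group $G$. A {\it
thickening} of $B$ is a compact oriented smooth 4-manifold $F$, built from
handles of index $\leq2$, together with a homotopy equivalence $F\simeq B$. A
quotient $D$ of $\D(B)$ determines a class $z_D\in H_2(F;D)$, and we denote its
self-intersection by
$$\lambda_F(D)\in(D\otimes D)_G.$$
We call $D$ an {\it isotropic module} for $B$ if it is finitely presented and
$\lambda_F(D)=0$ for some thickening $F$.
\end{definition}

\subsection{Discussion and basic properties}

Thickenings always exist: thicken the 1-skeleton and attach 2-handles along a
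framed link in the required homotopy class. If $x\in H^2(F,\partial F;D)$ is
Poincar\'e dual to $z_D$, then
$$\lambda_F(D)=\langle x,z_D\rangle=\langle x\cup x,[F]\rangle.$$
For example, if $B$ is a spine of an orientable 3-manifold, then $\D(B)$ itself
is isotropic, since the spine can be pushed off itself in the product with an
interval. We are looking for isotropic modules of positive rank.

\begin{lemma}[The Twisting Lemma]\label{twisting}
Let $E$ be a quotient of $\D(B)$ and $F$ a thickening. For every $a\in E$ and
$\epsilon=\pm1$ there is a thickening $F'$ with
$\lambda_{F'}(E)=\lambda_F(E)+\epsilon\,a\otimes a$.
\end{lemma}

\begin{proof}
Write $a=\sum_j\pm z_E(\tilde h_j)$, where the $\tilde h_j$ are 2-handles of
$\tilde F$ (repetitions allowed). Attach a new 2-handle $h_0$ to $F$ along a
small unknot with framing $\epsilon$. The result $F^+$ is homotopy equivalent
to $B\vee S^2$, and the new sphere has self-intersection $\epsilon$ and misses
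the spine of $F$. Fix a lift $\tilde h_0$. For each $j$ slide the handle
covered by $\tilde h_j$ over $h_0$, with the given sign, along a band that
lifts to a band from $\tilde h_j$ to $\tilde h_0$. Then delete $h_0$ to obtain
$F'\subset F^+$. The attaching circles have changed only by homotopies, so $F'$
is a thickening. Its class $z_E$ maps to $z_E+a[S^2]$ in $H_2(F^+;E)$, and the
formula follows.
\end{proof}

\subsection{Squares of cycles}

Let $V$ be an $\F_2G$-module and $z$ a 2-chain on $B$ with coefficients in $V$.
A {\it square} of $z$ is a 2-{\it cycle} $y$ with coefficients in $V\otimes V$
such that
$$y(\sigma)-z(\sigma)\otimes z(\sigma)\in(1+T)(V\otimes V)$$
for every 2-cell $\sigma$ of $\tilde B$. Homomorphisms of coefficients carry
squares to squares.

\begin{lemma}[The Squaring Lemma]\label{squaring}
Let $E$ be a quotient of $\D(B)$ which is torsion-free as an abelian group. If
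the reduction of $z_E$ modulo 2 has a square, then $E$ is a quotient of an
isotropic module.
\end{lemma}

\begin{proof}
Put $\bar E=E/2E$, and let $S\subset E\otimes E$ be the module of symmetric
tensors. The following facts are seen in a basis for finitely generated free
abelian groups, and so hold for $E$ by passing to the direct limit.
\begin{itemize}
\item $S$ is generated by the elements $a\otimes a$, and $S/2S$ is the module
of symmetric tensors in $\bar E\otimes\bar E$.
\item There is a surjection $\phi:S\to\bar E$ with $\phi(a\otimes a)=\bar a$.
Its kernel is $(1+T)(E\otimes E)$, which contains $2S$.
\item On $E\otimes E$ the kernel of $1+T$ is the image of $T-1$.
\end{itemize}
The square is therefore a class $y\in H_2(B;S/2S)$ with $\phi_*y=\bar z_E$.

Triangulate a thickening $F$ and order its vertices. All cochains below are
equivariant and vanish on $\partial\tilde F$. Since $G$ acts freely, they lift
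along surjections of coefficients. Let $x$ be a 2-cocycle dual to $z_E$, and
write $x_{ijk}$ for its value on the face $[ijk]$ of a simplex. Define cochains
with values in $E\otimes E$ by
\begin{gather*}
x^{[2]}[012]=x_{012}\otimes x_{012},\qquad
u[0123]=x_{023}\otimes x_{012}-x_{013}\otimes x_{123},\\
(x\cup x)[01234]=x_{012}\otimes x_{234}.
\end{gather*}
Up to sign these are Steenrod's cup-$i$ products \cite{steenrod}. Expanding and
using $\delta x=0$ gives
\begin{equation}\label{cup}
\delta x^{[2]}=(1+T)u,\qquad \delta u=(T-1)(x\cup x).
\end{equation}

Choose a 2-cochain $w$ with values in $S$ whose reduction modulo $2S$ is a
cocycle dual to $y$. Then $\phi w$ is cohomologous to $\bar x$, and after
changing $w$ by a coboundary we have $\phi w=\bar x=\phi x^{[2]}$. Hence
$$x^{[2]}-w=(1+T)b,\qquad \delta w=2c,$$
where $c$ has values in $S$. Also $\delta c=0$, because $S$ is torsion-free.
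As $2c=(1+T)c$, the first identity in (\ref{cup}) gives
$(1+T)(u-\delta b-c)=0$. Thus $u-\delta b-c=(T-1)b'$ for some 3-cochain $b'$.
Applying $\delta$ and the second identity, we get
$$(T-1)(x\cup x-\delta b')=0.$$
So $\lambda_F(E)$ is represented by an element of $S$, that is, by a sum of
terms $\pm a\otimes a$. By the Twisting Lemma we can change $F$ so that
$\lambda_F(E)=0$.

Finally, $E$ is the direct limit of the finitely presented quotients $D$ of
$\D(B)$ through which $\D(B)\to E$ factors, and $(E\otimes E)_G$ is the direct
limit of the groups $(D\otimes D)_G$. So $\lambda_F(D)=0$ for one of them.
\end{proof}

\section{Codes on a building}\label{section:codes}

The purpose of this section is to prove:

\begin{prop}\label{example}
There is a finite aspherical 2-complex with linear fundamental group which has
an isotropic module of positive rank.
\end{prop}

Let $m$ be a large integer, $s=2^m$ and $q=s^3$. The constants implied by
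$O(\cdot)$ are absolute. Let $\Q_q$ be the unramified extension of $\Q_2$ with
residue field $\F_q$, let $\Z_q$ be its ring of integers, and let $\Delta$ be
the Bruhat--Tits building of $SL_3(\Q_q)$. This is a contractible simplicial
2-complex whose triangles are called {\it chambers}. Each chamber has one
vertex of each of three {\it types} $0,1,2$. An edge lies in $q+1$ chambers,
and a vertex lies in
$$\nu=(q+1)(q^2+q+1)$$
chambers, one for each flag of the projective plane over $\F_q$.

The group $SL_3(\Q_q)$ contains a cocompact lattice $G$ \cite{bh}. Being
finitely generated, $G$ embeds in $SL_3({\mathbb C})$ and is residually finite.
After passing to a subgroup of finite index we may assume that every nontrivial
element moves every vertex a distance at least 3 in the 1-skeleton. Then
$B=G\backslash\Delta$ is a finite aspherical simplicial complex. Let $n$ be the
number of its chambers. It has $n/(q+1)$ edges and $n/\nu$ vertices of each
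type.

\subsection{Local codes}

The chambers of $\Delta$ are the cosets $gI$, where $I\subset SL_3(\Z_q)$
consists of the matrices that are upper triangular modulo 2. Let
$t_1,t_2,t_3:I\to\F_q^*$ be the diagonal entries modulo 2. The automorphism
$$\theta(g)=\Pi^{-1}g\Pi,\qquad
\Pi=\begin{pmatrix}0&1&0\\0&0&1\\2&0&0\end{pmatrix},$$
has order 3 and preserves $I$. It sends $\diag(a,b,c)$ to $\diag(c,a,b)$, and
$\diag(\gamma,1)$ to $\diag(1,\gamma)$ for $\gamma\in SL_2$.

All {\it degrees} $d$ below are multiples of $s-1$ with $0<d<q$. Then $q-1$
divides $d(1+s+s^2)$, so the character $\chi_d=t_1^d\,t_3^{-ds}$ of $I$
satisfies
\begin{equation}\label{character}
\chi_d\circ\theta=\chi_d^s.
\end{equation}
A {\it section of degree $d$} over a set of chambers is an $\F_q$-valued
function $f$ on the union of the corresponding cosets with
$f(gb)=\chi_d(b)f(g)$ for $b\in I$. Degrees add under multiplication. A section
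of degree $q-1$ is just a function on chambers.

The chambers containing an edge $e$ have the form
$g\,\theta^i(\diag(\gamma,1))I$, where $g$ and $i$ are fixed and $\gamma$
ranges over $SL_2(\Z_q)$. They are parametrized by the point
$[a:b]\in\PP^1(\F_q)$, where $(a,b)$ is the first column of $\gamma$ modulo 2.
Let $R_d(e)$ be the space of sections over these chambers such that
$f(g\,\theta^i(\diag(\gamma,1)))$ is a form of degree $d$ in
$(a^{s^i},b^{s^i})$. This is a Reed--Solomon code, twisted by a power of
Frobenius that depends on the type of $e$. Another choice of $g$ changes the
form by a linear substitution and a scalar, so $R_d(e)$ is well defined. We
will use three properties.
\begin{itemize}
\item[(R1)] $\dim R_d(e)=d+1$, and a nonzero element vanishes on at most $d$
chambers.
\item[(R2)] $R_d(e)\cdot R_{d'}(e)\subset R_{d+d'}(e)$ if $d+d'<q$.
\item[(R3)] The values of any element of $R_{q-1}(e)$ add up to 0.
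\end{itemize}
The last one holds because every monomial of degree $q-1$ in two variables has
sum 0 over $\F_q^2$.

The chambers containing a vertex $v$ of type $i$ have the form
$g\,\theta^i(h)I$, where $g$ is fixed and $h$ ranges over $SL_3(\Z_q)$. Reduce
$h$ modulo 2. Let $x$ be its first column and let $y$ be the last row of its
inverse, which is the cross product of its first two columns. Raising
coordinates to powers, put
$$\bx=x^{s^i},\qquad \by=y^{s^{i+1}}.$$
By (\ref{character}), a form of bidegree $(d,d)$ in $(\bx,\by)$ defines a
section of degree $d$ over the chambers at $v$. Let $H_d(v)$ be the space of
sections obtained in this way. It does not depend on $g$, and its dimension
$h_d$ does not depend on $v$.

The edges at $v$ are described by $h=h_0\diag(\gamma,1)$ and by
$h=h_0\diag(1,\gamma)$. In the first case $y$ is constant and $x$ is linear in
$(a,b)$. In the second case $x$ is constant and $y$ is linear in $(a,b)$. Hence
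elements of $H_d(v)$ restrict to elements of $R_d(e)$ on every edge $e$ at $v$.
In particular,
\begin{equation}\label{upper}
h_d\leq\frac{d+1}{q+1}\,\nu.
\end{equation}

\begin{lemma}[The Surface Lemma]\label{surface}
Suppose $s^2<d\leq q-s^2$ and put $\rho=d/q$. Then
$$h_d\geq q(d-s^2)^2\geq(\rho^2-O(1/s))\,\nu,$$
and a nonzero element of $H_d(v)$ vanishes on at most $3\rho\nu$ chambers.
\end{lemma}

\begin{proof}
Since $\sum x_jy_j=0$ and $s^3=q$, the points $(\bx,\by)$ lie on the subscheme
$$\mathcal S:\qquad \sum_j\bx_j^s\,\by_j=0,\qquad\sum_j\bx_j\,\by_j^{s^2}=0$$
of $\PP^2\times\PP^2$. (It is one of Shimada's Frobenius incidence varieties
\cite{shimada}.) In characteristic 2 the differentials of the two equations are
$\sum\bx_j^s\,d\by_j$ and $\sum\by_j^{s^2}d\bx_j$. They are independent
everywhere, so $\mathcal S$ is a smooth surface, and its ideal sheaf has the
resolution
$$0\to\OO(-s-1,-s^2-1)\to\OO(-s,-1)\oplus\OO(-1,-s^2)\to\mathcal I\to0.$$
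All line bundles on $\PP^2\times\PP^2$ have $H^1=0$, and the first one above
also has $H^2=0$. Thus $H^1(\mathcal I)=0$, so $\mathcal S$ is connected and
therefore irreducible. Put $N_j=\binom{j+2}{2}$. The resolution also shows that
the restrictions to $\mathcal S$ of the forms of bidegree $(d,d)$ make up a
space of dimension
$$N_d^2-N_{d-s}N_{d-1}-N_{d-1}N_{d-s^2}+N_{d-s-1}N_{d-s^2-1}.$$
Since $N_j-N_{j-1}=j+1$, this number equals
\begin{multline*}
(N_{d-1}-N_{d-s-1})(N_{d-1}-N_{d-s^2-1})\\
+(d+1)(N_d+N_{d-1})-(2d+2-s-s^2)N_{d-1}.
\end{multline*}
The second line is nonnegative, and the first is at least
$s(d-s)\cdot s^2(d-s^2)\geq q(d-s^2)^2$.

It remains to evaluate on chambers. For $p\in\PP^2(\F_q)$ consider the line
$$\by=p,\qquad\sum_j\bx_j\,p_j^{s^2}=0.$$
It lies on $\mathcal S$, since the $s$-th power of its equation is
$\sum\bx_j^s\,p_j=0$. The rational points of these $q^2+q+1$ lines are exactly
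the chambers at $v$. Let $\alpha,\beta$ be the hyperplane classes of the two
factors. The class $\alpha$ has nonnegative degree on every curve, and degree 1
on each of our lines. So a form of bidegree $(d,d)$ that is nonzero on
$\mathcal S$ vanishes identically on at most
$$\alpha\,(d\alpha+d\beta)(s\alpha+\beta)(\alpha+s^2\beta)=d(q+s^2+1)$$
of the lines. This number is less than $q^2+q+1$, and it is at most
$2\rho(q^2+q+1)$. On each remaining line the form has at most $d$ zeros among
$q+1$ rational points. Thus it defines a nonzero section, which vanishes on at
most $3\rho\nu$ chambers.
\end{proof}

\subsection{Counting equations}

A {\it codeword} of degree $d$ is a section over all chambers of $\Delta$ whose
restriction to every edge $e$ lies in $R_d(e)$. For small $\rho$ this is almost
three conditions per chamber. We now produce codewords from a much smaller
system, by an interpolation argument familiar from low degree tests \cite{ps}.

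Let $s^2<d\leq q-s^2$, and let $A$ be a $G$-invariant set of vertices of type
0. An edge joining types 1 and 2 is {\it bad} if at most $d$ of its chambers
have a vertex in $A$, and {\it good} otherwise. Define a $G$-invariant linear
system $\Sigma_d(A)$ as follows.
\begin{itemize}
\item There is an unknown $f_v\in H_d(v)$ for each vertex $v$ that has type 1
or 2 or belongs to $A$.
\item There is an equation $f_v=f_w$ in $R_d(vw)$ for each edge $vw$ that is
bad or has an endpoint in $A$.
\end{itemize}
The {\it excess} of such a system is the number of scalar unknowns minus the
number of scalar equations, both counted modulo $G$.

Consider a solution, not necessarily invariant, and a good edge $uw$. On each
chamber $vuw$ with $v\in A$ we have $f_u=f_v=f_w$. There are more than $d$ such
chambers, so $f_u=f_w$ on all chambers containing $uw$ by (R1). On bad edges
this is one of the equations. Therefore {\it the components of a solution are
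the restrictions of a single codeword} $f$.

\begin{lemma}\label{count}
Put each orbit of vertices of type 0 into $A$ independently with probability
$p=(d+s^2)/(q+1)$. Then each edge is bad with probability at most $1/s$, and
the expected excess of $\Sigma_d(A)$ is at least
$$\frac n\nu\,p\,h_d-O(n/s)\ \geq\ n\,(\rho^3-O(1/s)).$$
\end{lemma}

\begin{proof}
On an edge joining types 1 and 2, the number of chambers with a vertex in $A$
is binomial with mean $d+s^2$. By Chebyshev's inequality the edge is bad with
probability at most $(q+1)/4s^4\leq1/s$. So the expected excess is at least
$$\frac n\nu(2+p)h_d-\frac n{q+1}\Big(2p+\frac1s\Big)(d+1).$$
The subtracted term is $n(2\rho^2+O(1/s))$, and $h_d/\nu\geq\rho^2-O(1/s)$ by
the Surface Lemma.
\end{proof}

From now on let
$$d=(s-1)\lfloor s^2/m^2\rfloor,\qquad d'=q-1-2d.$$
Both degrees are in the range of the Surface Lemma, and $\rho=d/q$ is
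asymptotic to $m^{-2}$. Let $\tr:\F_q\to\F_2$ be the trace. If $\omega$ and $f$
have degrees $d'$ and $d$, then $\tr(\omega f^2)$ is an $\F_2$-valued function
on chambers, and it depends $\F_2$-linearly on $f$.

\begin{lemma}\label{multiplier}
There is a $G$-invariant codeword $\omega$ of degree $d'$ such that
$f\mapsto\tr(\omega f^2)$ is injective on $H_d(u)$ for all but a fraction
$O(1/s)$ of the orbits of vertices $u$ of type 1.
\end{lemma}

\begin{proof}
Let $\Omega$ be the space of invariant codewords of degree $d'$, and let
$\kappa(v)$ be the dimension of its restriction to the chambers at $v$. The
invariant solutions of $\Sigma_{d'}(A)$ form a space of dimension at least the
excess. By (R1), such a solution is determined by the $f_v$ with $v\in A$ and
by its restrictions to the bad edges. So the excess is at most
$$\sum_{v\in G\backslash A}\min\{h_{d'},\kappa(v)\}
+(d'+1)\cdot\#\{\text{bad edges of }B\}.$$
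Taking expectations and using Lemma \ref{count} in degree $d'$, we find
$$p\sum_v\big(h_{d'}-\min\{h_{d'},\kappa(v)\}\big)=O(n/s),$$
where $v$ runs over the vertices of type 0 in $B$. Here $p$ and $h_{d'}/\nu$
tend to 1 as $m\to\infty$. Hence $\kappa(v)\geq3\nu/4$ for all but a fraction
$O(1/s)$ of these vertices. The argument did not distinguish between the three
types, so the same is true for type 1.

Choose $\omega\in\Omega$ uniformly at random. Suppose that $\kappa(u)\geq3\nu/4$
and $0\neq f\in H_d(u)$. By the Surface Lemma $f$ vanishes on at most $\nu/4$
chambers, so the $\F_q$-linear map $\omega\mapsto\omega f^2$ has rank at least
$\nu/2$. Thus there are at least $\nu/2$ chambers on which the values of
$\omega f^2$ are independent and uniform, and $\tr(\omega f^2)=0$ with
probability at most $2^{-\nu/2}$. By (\ref{upper}) the space $H_d(u)$ has
$2^{3mh_d}\leq2^{\nu/4}$ elements. So injectivity fails at $u$ with probability
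at most $2^{-\nu/4}$, and some $\omega$ is as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
Fix $\omega$ as in Lemma \ref{multiplier}, and call the vertices of type 1
where injectivity fails {\it exceptional}. Choose $A$ so that $\Sigma_d(A)$ has
excess at least $n(\rho^3-O(1/s))$. View $\Sigma_d(A)$ as a system over $\F_2$,
which multiplies the excess by $3m$. Add the equation $f_u=0$ for each
exceptional $u$. For each chamber $\sigma$ add an unknown $z(\sigma)\in\F_2$
and the equation
\begin{equation}\label{z}
z(\sigma)=\tr(\omega f_u^2)(\sigma),
\end{equation}
where $u$ is the vertex of $\sigma$ of type 1. For $m$ large, the excess
$\varepsilon$ of the new system satisfies
\begin{equation}\label{excess}
\varepsilon\geq3mn\,(\rho^3-O(1/s))>\frac{3n}{q+1}.
\end{equation}
Let $V$ be the $\F_2G$-module whose generators are the scalar unknowns and
whose relations are the scalar equations. The solutions of the system are the
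linear functionals $V\to\F_2$. We view $z$ as a 2-chain with coefficients in
$V$.

\medskip
{\bf Claim 1.} $V$ has a presentation with the $n$ generators $z(\sigma)$ and
$n-\varepsilon$ relations.

Suppose that some of the equations say that an injective linear function of
$f_v$ equals an expression in the other unknowns. After a change of basis among
these equations, we can use one of them for each coordinate of $f_v$ to
eliminate that coordinate. This Tietze move preserves the excess. We apply it
equivariantly in three rounds.

First, for $w$ of type 2, use all equations involving $f_w$. If $f_w$ vanishes
on the edges occurring in them, then it vanishes on the bad edges at $w$, and
on the good ones by (R1), so $f_w=0$. Next, for $v\in A$, use the equations on
the edges from $v$ to vertices of type 1. Every chamber at $v$ contains such an
edge. Last, for $u$ of type 1, use $f_u=0$ if $u$ is exceptional and (\ref{z})
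if it is not. The equations used for a vertex involve no other vertex of the
same type, and they are unchanged by earlier rounds. This proves the claim.

\medskip
{\bf Claim 2.} The chain $z$ has a square.

Let $(e_j)$ be a basis of $V$ over $\F_2$. The $j$-th coordinate functional is
a solution, so it determines a codeword $f_j$ of degree $d$. On any given
chamber only finitely many $f_j$ are nonzero, and
$z(\sigma)=\sum_j\tr(\omega f_j^2)(\sigma)\,e_j$. Put
$$y(\sigma)=\sum_{j,l}\tr(\omega f_jf_l)(\sigma)\;e_j\otimes e_l.$$
Since $\tr(\omega ff')$ is $\F_2$-bilinear in $f$ and $f'$, the chain $y$ does
not depend on the basis. As $\omega$ is invariant, $y$ is therefore
equivariant. It is a cycle by (R2) and (R3), because $d'+2d=q-1$. The tensors
$y(\sigma)$ and $z(\sigma)\otimes z(\sigma)$ are symmetric and have the same
diagonal entries, so their difference is in the image of $1+T$.

\medskip
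Now lift the relations of Claim 1 to $\Z G$ in any way and impose them on
$\D(B)$. The resulting module has $n$ generators and $3n/(q+1)+n-\varepsilon$
relations, so it has positive rank by (\ref{excess}). Its quotient $E$ by the
$\Z$-torsion has the same rank, because $\ell^2G$ is torsion-free. There is a
homomorphism $V\to E/2E$ that sends $z$ to the reduction of $z_E$. By Claim 2
and the Squaring Lemma, $E$ is a quotient of an isotropic module $D$, and
$\rk D\geq\rk E>0$.
\end{proof}

\begin{remark}
The Surface Lemma and Claim 2 depend on characteristic 2. The only thing that
has to survive in characteristic 0 is the count of generators and relations.
\end{remark}

\section{The main construction}\label{section:main}

In this section $B$ is a finite aspherical simplicial 2-complex with
fundamental group $G$, and $D$ is an isotropic module of positive rank. We fix
a thickening $F$ with $\lambda_F(D)=0$.

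\begin{thm}\label{main}
There is a finite aspherical 5-complex $Z$ with $b_5^{(2)}(Z)>0$ which is
homotopy equivalent to a compact PL 9-manifold.
\end{thm}

We will build an aspherical 3-complex $X$ whose relative 3-cycles have
boundaries satisfying the relations of $D$. We have no control over the
intersection numbers of these 3-cycles. The complex $Z$ is assembled from
copies of $X\times B$ and $B\times X$ so that each kind of piece imposes the
relations of $D$ on the factor $B$ of the other kind. Every intersection number
then acquires the factor $\lambda_F(D)=0$.

\subsection{The complex}

Write $D=\D(B)/J$, and let $J$ be generated by the classes of finitely
supported 2-cochains $r_1,\dots,r_a$ on $\tilde B$. Wedge circles
$c_1,\dots,c_a$ to the 1-skeleton of $B$, and map the resulting graph to $B$ by
collapsing them. Choose a lift of each $c_j$ to the induced $G$-cover. For each
2-cell $\sigma$ of $B$ attach a 2-cell along the loop $\partial\sigma$
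multiplied by conjugates of the $c_j^{\pm1}$. Choose these conjugates so that,
for every lift $\tilde\sigma$, the corresponding cell of the cover runs
algebraically $r_j(\tilde\sigma)$ times over the chosen lift of $c_j$. We obtain
a finite 2-complex $L$ with a map $L\to B$. If $\hat L$ is the induced
$G$-cover, then
\begin{equation}\label{L}
H^2_c(\tilde B)\to H^2_c(\hat L)\quad\text{is the quotient map }\D(B)\to D.
\end{equation}

Triangulate $L$ as a flag complex whose vertices have three colors, with
adjacent vertices colored differently; any barycentric subdivision will do. The
{\it mirror} of a vertex is its closed star in the next barycentric
subdivision. Let $L_i$ be the union of the mirrors of color $i$. Let $K$ be the
mapping cylinder of $L\to B$. It is a 3-complex containing $L$ and $B$ as
disjoint subcomplexes. Let $\Phi=(\Z/2)^r$ be a group of large order $\mu=2^r$.
Define
$$X=(\Phi^3\times K)/\!\sim,\qquad Y=\Phi^3\times B\subset X,$$
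where $(\phi,p)\sim(\phi',p)$ if $\phi_i=\phi_i'$ for all $i$ with
$p\notin L_i$. Finally, put
$$Z=(X\times Y)\cup(Y\times X)\subset X\times X,\qquad\G=\pi_1(Z).$$

Let $W$ be the group generated by one copy of $\Phi$ for each vertex of
$\hat L$, where the copies at adjacent vertices commute. It is a right-angled
Coxeter group, and $G$ acts on it by permuting the copies.

\begin{lemma}\label{aspherical}
The complex $Z$ is aspherical, and $\G$ is a subgroup of finite index in
$(W*W)\rtimes(G\times G)$, where each copy of $G$ acts on its own copy of $W$
and centralizes the other.
\end{lemma}

\begin{proof}
In $W\times\tilde K$ identify $(w,p)$ with $(w',p)$ whenever $w^{-1}w'$ lies in
the subgroup generated by the copies of $\Phi$ whose mirrors contain $p$. Call
the quotient $\mathcal U$. Since $\tilde K$ is contractible, it is homotopy
equivalent relative to $\hat L$ to the cone on $\hat L$. So $\mathcal U$ is
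homotopy equivalent to the standard realization of the right-angled building of
the graph product $W$. This realization is contractible \cite{davis:buildings};
for our infinite graph, take the union over finite full subgraphs.

The group $W\rtimes G$ acts on $\mathcal U$. The coloring defines a
homomorphism $W\rtimes G\to\Phi^3$ which is injective on point stabilizers. Its
kernel acts freely with quotient $X$. Thus $X$ is aspherical with universal
cover $\mathcal U$, and the components of $Y$ are $\pi_1$-injective. It follows
that $Z$ is a connected graph of aspherical spaces with $\pi_1$-injective edge
spaces $B\times B$, so it is aspherical. The Borel construction of the action
of $\Phi^3\times\Phi^3$ on $Z$ has fundamental group
$$\big((W\rtimes G)\times G\big)*_{G\times G}\big(G\times(W\rtimes G)\big)
=(W*W)\rtimes(G\times G),$$
and $\G$ has index $\mu^6$ in it.
\end{proof}

\begin{lemma}\label{betti}
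If $\mu$ is large enough, then $b_5^{(2)}(Z)>0$.
\end{lemma}

\begin{proof}
Let $X'\subset X$ be the image of $\Phi^3\times L$, and put
$Z'=(X'\times Y)\cup(Y\times X')$. The interior of a triangle of the subdivided
$L$ meets exactly one $L_i$. So $Z'$ has $c\mu^5$ cells of dimension 4, with
$c$ independent of $\mu$. The complement $Z\setminus Z'$ consists of $\mu^6$
copies of
$$C=\big((K\setminus L)\times B\big)\cup\big(B\times(K\setminus L)\big),$$
each $\pi_1$-injective with fundamental group $G\times G$. By (\ref{L}) and the
exact sequence of the closed subset $\tilde B\times\tilde B$, the module
$H^5_c(\tilde C)$ is the cokernel of
$$\D(B)\otimes\D(B)\to\big(D\otimes\D(B)\big)\oplus\big(\D(B)\otimes D\big),$$
where both components are, up to sign, the quotient maps. This cokernel is
$D\otimes D$, which has rank at least $(\rk D)^2$ over $G\times G$. Induction
to $\G$ preserves dimension. So the $\ell^2$ 5-chains on $\tilde Z$ with
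boundary in $\tilde Z'$ form a space of dimension at least $\mu^6(\rk D)^2$,
and
$$b_5^{(2)}(Z)\geq\mu^6(\rk D)^2-c\mu^5.\qedhere$$
\end{proof}

Let $V$ be a $\G$-module and $\zeta\in H_5(Z;V)$. On a component $X\times B$ of
$X\times Y$, the cycle $\zeta$ restricts to a cycle relative to $Y\times B$. By
(\ref{top}), this is a homomorphism $\D(X,Y)\otimes\D(B)\to V$ of modules over
$\pi_1(X)\times G$.

\begin{lemma}[The Filter Lemma]\label{filter}
This homomorphism factors through $\D(X,Y)\otimes D$. The symmetric statement
holds for the components of $Y\times X$.
\end{lemma}

\begin{proof}
The space $\tilde X$ is a union of copies of $\tilde K$, and each of them
contains one component $\tilde B$ of the preimage of $Y$. The coboundary map
$\delta:H^2_c(\tilde B)\to\D(X,Y)$ factors through the group
$H^3_c(\hat L\times(0,1))=H^2_c(\hat L)$ of the adjacent open cylinder. By
(\ref{L}), $\delta$ vanishes on $J$. Since every 3-cell lies in such a
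cylinder, (\ref{L}) also shows that the images of all these maps $\delta$
generate $\D(X,Y)$. So it suffices to prove that $\zeta$ vanishes on
$\delta a\otimes b$ for $a\in H^2_c(\tilde B)$ and $b\in J$.

Represent $a$ and $b$ by finitely supported cochains. The 4-cochain $a\times b$
is supported in a copy of $\tilde B\times\tilde B$ in $\tilde Z$. This copy
lies in exactly two pieces: the given $\tilde X\times\tilde B$ and a piece
$\tilde B\times\tilde X$. The coboundary of $a\times b$ is $\delta a\times b$
on the first piece and $\pm a\times\delta b$ on the second. The cycle $\zeta$
vanishes on the sum. It also vanishes on the second term, because $\delta b=0$
in $\D(X,Y)$. Hence it vanishes on the first.
\end{proof}

\subsection{The thickening}

Let $\bF=\Phi^3\times F$, so that $\bF\simeq Y$. We first construct a compact
oriented 6-manifold $Q$, with $\partial_1Q=[0,1]\times\bF$ in its boundary,
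such that $(Q,\partial_1Q)\simeq(X,Y)$.

The projection $X\to K\to B\simeq F$ pulls the tangent bundle of $F$ back to a
bundle $\tau$ over $X$. Start with a collar on $\partial_1Q$. On the far side
of the collar attach one handle for each cell of $X\setminus Y$, maintaining a
stable isomorphism between the tangent bundle and the pullback of $\tau$. This
is surgery below the middle dimension \cite[Chapter 1]{wall:surgery}. Indeed,
the cells have dimension $j\leq3$, so by general position the attaching map of
a $j$-cell can be deformed to an embedding of $S^{j-1}$ in the 5-manifold on
the far side. Its normal bundle has rank $6-j>j-1$, so the stable framing
supplied by $\tau$ over the cell comes from a framing.

Now glue $Q\times\bF$ to $\bF\times Q$ along
$$N_0=[0,1]\times\bF\times\bF=\partial_1Q\times\bF=\bF\times\partial_1Q.$$
The result is a compact orientable 10-manifold $N\simeq Z$. A bicollar on $N_0$
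is built from handles of index $\leq4$, and $N$ is obtained from it by
attaching handles of index $\leq3+2$. Turning the handles upside down, we see
that the pair $(N,\partial N)$ is 4-connected.

\begin{lemma}[The Push-off Lemma]\label{pushoff}
The homotopy equivalence $Z\to N$ is homotopic to a map into $\partial N$.
\end{lemma}

\begin{proof}
Let $V=\D(Z)$, let $\zeta\in H_5(N;V)$ be the universal cycle, and let
$x\in H^5(N,\partial N;V)$ be its Poincar\'e dual. We first show that
$\langle x,\zeta\rangle=0$ in $(V\otimes V)_\G$.

The wall $N_0$ deformation retracts to $\{1\}\times\bF\times\bF$, which lies in
$\partial N$. So $x$ determines a class $\xi\in H^5(N,N_0;V)$ with the same
image in $H^5(N;V)$. By excision, $\langle x,\zeta\rangle$ is the sum over the
pieces $Q\times F$ and $F\times Q$ of the pairings of $\xi$ with $\zeta$, both
taken relative to $N_0$.

Consider a piece $Q\times F$. By the Filter Lemma, $\zeta$ restricts there to
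$\eta_*(\zeta_Q\times z_D)$, where $\zeta_Q\in H_3(Q,\partial_1Q;\D(X,Y))$ is
the universal cycle and
$$\eta:\D(X,Y)\otimes D\to V$$
is a homomorphism. Let $\partial_0Q$ be the closure of
$\partial Q\setminus\partial_1Q$, and let
$$x_Q\in H^3(Q,\partial_0Q;\D(X,Y)),\qquad x_F\in H^2(F,\partial F;D)$$
be dual to $\zeta_Q$ and $z_D$. Duality is compatible with products and with
restriction to submanifolds of codimension 0. So $x$ restricts to
$\pm\eta_*(x_Q\times x_F)$ on our piece. Since $\{1\}\times\bF\subset
\partial_0Q$, the class $x_Q$ determines a class $\xi_Q$ relative to
$\partial_1Q$, just as $x$ determined $\xi$. Then $\xi$ restricts to
$\pm\eta_*(\xi_Q\times x_F)$, with $x_F$ now viewed as an absolute class. The
contribution of the piece is therefore, up to sign, the image under
$\eta\otimes\eta$ of
$$\langle\xi_Q,\zeta_Q\rangle\otimes\langle x_F,z_D\rangle
=\langle\xi_Q,\zeta_Q\rangle\otimes\lambda_F(D)=0.$$
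The pieces $F\times Q$ are treated in the same way. Thus
$\langle x,\zeta\rangle=0$.

By (\ref{top}), this says that $x$ maps to 0 in $H^5(N;V)$. For any
$\G$-module $V'$, every class in
$$H^5(N,\partial N;V')\cong H_5(N;V')=\operatorname{Hom}_\G(V,V')$$
is the image of $x$ under a homomorphism of coefficients. Hence the map
$H^5(N,\partial N;V')\to H^5(N;V')$ is zero for all $V'$.

Convert $\partial N\to N$ into a fibration. Its fiber is 3-connected. The
primary obstruction to a section lies in $H^5(N;V')$, where $V'$ is $\pi_4$ of
the fiber. It vanishes on $\partial N$, over which there is a section. So it
comes from $H^5(N,\partial N;V')$ and is zero. There are no further
obstructions over $Z$, since $\dim Z=5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the embedding theorem of Stallings and Wall \cite{wall:thickenings}: if
$k\leq l-3$, then a $(2k-l+1)$-connected map from a finite $k$-complex to an
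$l$-manifold is homotopic to a homotopy equivalence onto a compact submanifold
of codimension 0. The map $Z\to\partial N$ given by the Push-off Lemma induces
isomorphisms on $\pi_i$ for $i\leq3$, because $(N,\partial N)$ is 4-connected.
So the theorem applies with $k=5$ and $l=9$. Lemmas \ref{aspherical} and
\ref{betti} give the remaining assertions.
\end{proof}

\section{Reflection groups}\label{section:reflection}

It remains to check linearity and to close up the manifold. For a countable
simplicial graph $\Lambda$, let $W_\Lambda$ be the right-angled Coxeter group
with one generator for each vertex, where adjacent generators commute.

\begin{definition}
Let a group $H$ act on $\Lambda$. An $H$-invariant function
$\kappa:\Lambda^{(0)}\times\Lambda^{(0)}\to\R$ has {\it finite rank} if the
functions $\kappa(\cdot,v)$ span a finite-dimensional space. The action is {\it
polynomial} if there are invariant functions $\phi,\psi$ of finite rank such
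that
\begin{enumerate}
\item $\phi(v,v)=1$ and $\psi(v,v)=0$ for all $v$,
\item $\phi(v,v')=\psi(v,v')=0$ if $v$ and $v'$ are adjacent, and
\item $\psi(v,v')>0$ for all other pairs.
\end{enumerate}
\end{definition}

If the actions of $H_1$ on $\Lambda_1$ and of $H_2$ on $\Lambda_2$ are
polynomial, then so is the action of $H_1\times H_2$ on
$\Lambda_1\sqcup\Lambda_2$: set $\phi=0$ and $\psi=1$ on mixed pairs. The next
lemma should be compared with \cite{berlai}, which treats graph products over
finite graphs.

\begin{lemma}[The Linearity Lemma]\label{linearity}
Let a subgroup $H$ of $GL_N(\R)$ act on $\Lambda$.
\begin{enumerate}
\item If $\Lambda$ is locally finite and $H$ acts freely on the vertices with
finitely many orbits, then the action is polynomial.
\item If the action is polynomial, then $W_\Lambda\rtimes H$ is linear over
$\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let the $v_i$ represent the orbits, and let $S_{ij}$ be the finite set of
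$h\in H$ such that $hv_j$ is equal or adjacent to $v_i$. Using the Euclidean
norm on matrices, put
$$\psi(hv_i,h'v_j)=\prod_{a\in S_{ij}}\|h^{-1}h'-a\|^2.$$
Choose a polynomial $p_i$ in the matrix entries which is 1 at the identity and
0 on the rest of $S_{ii}$. Put $\phi(hv_i,h'v_i)=p_i(h^{-1}h')$, and let $\phi$
vanish on pairs from different orbits. Both functions are polynomials of
bounded degree in the entries of $h^{-1}$, so they have finite rank.

2. For $t\in\R$ put $\kappa=\phi-t\psi$. Let the generator $v$ act on functions
$f:\Lambda^{(0)}\to\R$ by
$$f\mapsto f-2f(v)\,\kappa(\cdot,v).$$
These maps are involutions, and they commute for adjacent vertices. Together
with the permutation action of $H$ they define a representation of
$W_\Lambda\rtimes H$. It preserves the finite-dimensional space $U$ spanned by
the constant function $\mathbf 1$ and all the $\phi(\cdot,v)$ and
$\psi(\cdot,v)$.

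Let $1\neq w\in W_\Lambda$ be a word in a finite set of vertices $\Lambda_0$.
For large $t$ we have $\kappa(v,v')\leq-1$ for all distinct nonadjacent
$v,v'\in\Lambda_0$. By the theorem of Tits and Vinberg (\cite{vinberg}; see also
\cite[\S4.3]{bb}), under this condition the subgroup generated by $\Lambda_0$
acts on $\R^{\Lambda_0}$ so that every vector with positive coordinates has
trivial stabilizer. Restricting functions to $\Lambda_0$, we conclude that
$w\mathbf 1\neq\mathbf 1$ for large $t$. Since $w\mathbf 1$ is a polynomial in
$t$, this holds for all but finitely many $t$. As $W_\Lambda$ is countable,
there is a $t$ for which it acts faithfully on $U$. Then $U\oplus\R^N$, where
the action on $\R^N$ is through the quotient $H$, is a faithful representation
of $W_\Lambda\rtimes H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{2}]
Apply Theorem \ref{main} to the complex of Proposition \ref{example}. We have
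$W=W_\Lambda$ for a locally finite graph $\Lambda$ with vertex set
$\hat L^{(0)}\times\{1,\dots,r\}$, on which $G\subset GL_6(\R)$ acts freely
with finitely many orbits. So the action of $G\times G$ on
$\Lambda\sqcup\Lambda$ is polynomial, and $(W*W)\rtimes(G\times G)$ is linear.
By Lemma \ref{aspherical}, so is $\G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1}]
Let $P$ be the 9-manifold of Theorem \ref{2}. Triangulate $\partial P$, and let
$\Lambda$ now be the 1-skeleton of the barycentric subdivision of
$\partial\tilde P$. By Davis's reflection group trick
\cite[\S11.1]{davis:book}, the group $W_\Lambda\rtimes\G$ acts properly and
cocompactly on a contractible PL 9-manifold without boundary, which is tiled by
copies of $\tilde P$. Coloring each barycenter by the dimension of its simplex
gives a homomorphism $W_\Lambda\rtimes\G\to(\Z/2)^9$ whose kernel acts freely.
The quotient by this kernel is a closed aspherical 9-manifold $M$. Its
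fundamental group is linear by the Linearity Lemma.

Starting from $\G$, build $W_\Lambda\rtimes\G$ by adjoining one $\G$-orbit of
barycenters at a time, in order of increasing dimension. Adjoining the orbit of
the barycenter of a $j$-simplex $\sigma$ replaces the current group $H$ by
$$H'=H*_C(C\times\Z/2),$$
where $C$ is the right-angled Coxeter group of the barycentric subdivision of
$\partial\sigma$. Avramidi, Okun and Schreve proved that $b_i^{(2)}(C)=0$ for
$i\neq j/2$ \cite[Theorem 1.1]{aos:edge}; this is also a case of
\cite[Theorem 1.1]{choi}. As $j\leq8$, we have $b_5^{(2)}(C)=0$. The
Mayer--Vietoris sequence then gives $b_5^{(2)}(H')\geq b_5^{(2)}(H)$. Therefore
$$b_5^{(2)}(M)=2^9\,b_5^{(2)}(W_\Lambda\rtimes\G)\geq2^9\,b_5^{(2)}(\G)>0,$$
and $b_4^{(2)}(M)=b_5^{(2)}(M)$ by Poincar\'e duality.
\end{proof}

\section{Questions}

The construction leaves the following problems open.

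\medskip
\noindent 1. What is the least dimension in which the Singer conjecture fails
for a residually finite group? Our number is $9=2(3+2)-1$. The complex $X$
needs three dimensions to impose linear conditions on 2-cycles, and the factor
$B$ needs two more to cancel the resulting intersections.

\medskip
\noindent 2. Is $(-1)^k\chi(M)\geq0$ for every closed aspherical $2k$-manifold
$M$ with residually finite fundamental group? The even-dimensional manifolds of
Corollary \ref{3} have Euler characteristic 0.

\medskip
\noindent 3. Does the Singer conjecture hold for residually finite hyperbolic
groups, or for Riemannian manifolds of nonpositive curvature? Our groups
contain $G\times G$, where $G$ is a lattice in $SL_3(\Q_q)$.

\medskip
\noindent 4. Which finite aspherical 2-complexes have an isotropic module of
positive rank? For example, is there one for some torsion-free cocompact
lattice in $SL_3(\Q_p)$ with $p$ odd?

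\end{document}
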